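# Global stability of Minkowski spacetime below the bounded $L^2$ curvature threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the global stability of Minkowski spacetime for vacuum data that are small only in a weighted $H^{q+1}\times H^q$ norm with $q=\frac{24}{25}$. The curvature of the data may be arbitrarily large in $L^2$, and the maximal development is causally geodesically complete. The main difficulty is that this norm does not control the connection in $L^1_tL^\infty_x$. We overcome it by a trilinear estimate based on a double null structure. We then use a foliation on which the perturbation is halved over every time interval of a fixed length.

## 1. Introduction

### 1.1. The Cauchy problem for the vacuum equations

We study Lorentzian $4$-manifolds $(\mathcal M,\mathbf g)$ with $\mathbf{Ric}(\mathbf g)=0$. A maximal initial data set on $\mathbb R^3$ consists of a Riemannian metric $g$ and a symmetric $2$-tensor $k$ such that
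$$R(g)=|k|^2,\qquad \operatorname{div}k=0,\qquad \operatorname{tr}k=0 .$$
Smooth data have a unique maximal globally hyperbolic development [CBG]. We ask how weak a norm can be if closeness to $(e,0)$ in that norm is to force completeness of the development.

### 1.2. Previous works

After Friedrich's result for hyperboloidal data [Fr], the stability of Minkowski spacetime was established by Christodoulou–Klainerman [CK]. Other proofs are due to Lindblad–Rodnianski [LR], Hintz–Vasy [HV] and Luk–Oh–Warnick [LOW]. Bieri [Bi] lowered both the decay and the regularity. Shen [Sh1, Sh2] then reached the sharp decay rate. All these theorems require smallness of at least three derivatives of the metric. In spherical symmetry, with a scalar field, the sharp thresholds were found by Shen–Wan [SW].

The local theory needs less. It holds in $H^{2+}$ by Klainerman–Rodnianski [KR] and Smith–Tataru [ST], and in $H^2$ by the bounded $L^2$ curvature theorem of Klainerman–Rodnianski–Szeftel [KRS]. Below $H^2$ one loses control of null hypersurfaces, and for this reason $H^2$ was expected in [KRS] to be optimal.

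### 1.3. Initial data and comparison of stability results

We use the notation of [Sh2]. For an integer $m\ge0$, let
$$\|\phi\|_{H_b^{m,\ell}}^2=\sum_{|\alpha|\le m}\int\langle x\rangle^{2\ell+2|\alpha|}|\partial^\alpha\phi|^2\,dx,$$
and define fractional orders by interpolation. Let $g_M$ be the spatial Schwarzschild metric of mass $M\ge0$ in area radius coordinates. It is extended to the interior so that $g_M-e=O(M)$ with all derivatives.

**Definition 1.1.** For $s>3$, the *$(s,q)$-size* of a data set is
$$\|g-g_M\|_{H_b^{q+1,\frac{s-4}2}}+\|k\|_{H_b^{q,\frac{s-2}2}}+M.$$
The data are *regular* if this quantity is finite for every $q$.

The value $q=1$ corresponds to curvature in $L^2$, and $q=\frac12$ is critical for scaling. The earlier entries in the following table are taken from [Sh2].

| Reference | $s$ | $q$ |
|---|---|---|
| Christodoulou–Klainerman | $4$ | $3$ |
| Lindblad–Rodnianski | $3+$ | $6$ |
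| Bieri | $2$ | $2$ |
| Shen [Sh2] | $1$ | $2$ |
| Present paper | $(3,\infty)$ | $24/25$ |

In [Sh2, §1.3], $q=\frac32$ is described as the expected limit of the method used there, and the cases $q=1$ and $\frac12\le q<1$ are raised as open problems.

### 1.4. Main result

**Theorem 1.2.** *Let $s>3$ and $q\ge\frac{24}{25}$. There is $\varepsilon_0>0$ such that every regular maximal vacuum data set of $(s,q)$-size at most $\varepsilon_0$ has a causally geodesically complete maximal development. In suitable global coordinates on its future, the metric stays uniformly close to the Minkowski metric and converges to it.*

The precise estimates are in Theorem 3.1.

**Remark 1.3.** As in [KRS], the theorem concerns smooth solutions, and no bound is imposed on the higher norms of the data. We do not address uniqueness for nonsmooth data. The exponent $\frac{24}{25}$ is not optimized. We do not treat $s\le3$ or the scale-invariant case $q=\frac12$.

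### 1.5. Outline of the proof and main ingredients

**The foliation.** We foliate Minkowski space by Cauchy hypersurfaces that are nearly hyperboloids inside the light cone and nearly cones outside it. After a conformal rescaling they have bounded geometry, and linear waves decay exponentially in the new time. This geometry is close to the edge-b geometry of [Hi] and, inside the cone, to the Milne geometry of [AM2]. It then suffices to halve the norm over one slab of fixed length $T$, and constants in nonlinear errors may depend on $T$ in any way. An iteration over slabs is also used in [DHRT].

**High frequencies.** We use a variant of the elliptic gauge of [AM1]. Up to smoother terms, the perturbation of the inverse spatial metric is divergence free. In each cubic term of the energy identity, every derivative is contracted with a divergence-free index or with the other derivative. The symbol therefore vanishes to second order at parallel frequencies.

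At larger angles we divide by the null form $Q_0$ (see [KM]) and integrate by parts. This produces cubic terms of the same kind with smaller coefficients, and the resulting recursion closes. The gain exceeds the loss in Tataru's Strichartz estimates [Ta], so no optical function is needed. The idea of trading null structure against Strichartz losses comes from the works of Ai–Ifrim–Tataru [AIT] and Moschidis–Rodnianski [MR] on timelike minimal surfaces.

**Low frequencies.** Here the problem is linear to leading order. The curvature decays by the Bel–Robinson identity. The infinitesimal rigidity of hyperbolic space shows that the rest of the perturbation is nearly pure gauge. We remove it by solving on the slab a second time, with a suitable source in the gauge condition.

### 1.6. Structure of the paper

Section 2 describes the foliation and the gauge. Section 3 reduces the main theorem to intermediate results. Sections 4–6 contain the estimates on one slab. Section 7 proves the contraction and Section 8 proves completeness.

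## 2. Preliminaries

We fix $s>3$ and set
$$N=\tfrac{s-1}2>1,\qquad q=0.96,\qquad q'=1.26,\qquad \delta=0.28 .$$
It suffices to treat this value of $q$. The letter $p$ stands for either $q$ or $q'$, and smallness is only assumed for $p=q$. We use standard Littlewood–Paley theory [BCD] and the uniform pseudodifferential calculus on manifolds of bounded geometry [Shu].

### 2.1. Geometric set-up

On $\{x^0\ge0\}$ define coordinates $(t,y)$ by $x^0=\langle y\rangle\sinh t$ and $x=y\cosh t$, and write $|y|=\sinh\varrho$. The Minkowski metric is $\eta=\Omega^2\bar{\mathbf g}$, where
$$\bar{\mathbf g}=-dt^2+\bar g,\qquad \bar g=d\varrho^2+a^2d\sigma_{\mathbb S^2},\qquad \Omega^2=\cosh^2t+\sinh^2\varrho,\qquad a=\fr{\cosh t\,\sinh\varrho}{\Omega}.$$
The slices $(\Sigma_t,\bar g)$ have uniformly bounded geometry. The tensors $d\log\Omega$ and $\bar k:=\frac12\partial_t\bar g$ are bounded with all derivatives, and
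$$0\le\bar k=(\partial_t\log a)\,a^2d\sigma_{\mathbb S^2}\le\bar g.\tag{2.1}$$
The unit normal $\mathbf n=\Omega^{-1}\partial_t$ is a radial boost of $\partial_{x^0}$ with rapidity $\min(t,\varrho)+O(1)$. In an $\eta$-orthonormal frame containing $\mathbf n$, the position vector has size $O(\Omega)$.

Our weights are $m=(1+e^{-t}\cosh\varrho)^N$ and $\varpi=m^{1-1/N}$. They satisfy
$$\varpi\Omega\simeq e^tm,\qquad \partial_t\varpi+|\bar\nabla\varpi|\le0.\tag{2.2}$$

To account for the mass, write the Schwarzschild metric as
$$\mathbf g_S=\Big(1-\frac{2M}{r_S}\Big)\big(-(dx^0)^2+dr^2\big)+r_S^2\,d\sigma_{\mathbb S^2},\qquad r=|x|=r_S+2M\log(r_S-2M).$$
Let $\chi_*$ be a nondecreasing cutoff equal to $0$ on $(-\infty,2]$ and to $1$ on $[3,\infty)$. The *reference metric* is
$$\hat{\mathbf g}=\eta+\chi_*(\varrho-t)(\mathbf g_S-\eta).$$
It has zero shift, and we mark its other ADM variables with hats.

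### 2.2. Function spaces

A tensor is measured in a $\bar{\mathbf g}$-orthonormal frame, after multiplication by the power of $\Omega$ that makes it dimensionless. For instance, we measure $\Omega^{-2}g$ and $\Omega^{-1}k$. These factors are suppressed in schematic formulas. On $\Sigma_t$ put
$$\|\phi\|_{H^j}:=\|m\phi\|_{H^j(\bar g)},\qquad \|\phi\|_{\mathcal B^r}:=\|m\phi\|_{B^r_{2,\infty}(\bar g)} .$$
A perturbation is *regular* if it lies in every $H^j$ and depends smoothly on $t$. We recall that $\mathcal B^{r_1}\cdot\mathcal B^{r_2}\subset\mathcal B^r$ if $r_1+r_2>0$, $r_i\ne\frac32$ and $r\le\min(r_1,r_2,r_1+r_2-\frac32)$.

With all derivatives, $\hat{\mathbf g}-\eta=O(Mr^{-1}\log r)=O(Me^{-3t/2})$. The Ricci tensor of $\hat{\mathbf g}$ is supported in $2\le\varrho-t\le3$, a set of volume $O(e^{2t})$. Hence it is $O(Me^{-t/2})$ in every $H^j$, as are its time derivatives. We write $\mathfrak f$ for terms linear in it.

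Fix a nonincreasing cutoff $\varphi$ on $[0,\infty)$ equal to $1$ near $0$. Let $1-A_\mu$ be the mollifier on $\Sigma_t$ with symbol $\varphi(|\xi|_{\bar g}/\mu)$. It is defined by the exponential map and parallel transport, with its kernel cut off to small balls. The operators $A_\mu$ have order zero uniformly in $\mu$, and their full symbols are $O(\mu^{-\infty})$ for $|\xi|\ll\mu$. Uniformly in $t$,
$$\|\phi\|_{\mathcal B^p}\simeq\|\phi\|_{H^0}+\sup_{\mu\ge1}\mu^p\|A_\mu\phi\|_{H^0}.\tag{2.3}$$

### 2.3. The gauge and the reduced equations

Write $\mathbf g=-n^2dt^2+g_{ij}(dy^i+\beta^idt)(dy^j+\beta^jdt)$, and set
$$\mathbf h=\mathbf g-\hat{\mathbf g},\quad h=g-\hat g,\quad \pi=k-\hat k,\quad u=(h,\bar\nabla h,\pi),\quad Y=\big(\Omega^{-1}(n-\hat n),\beta\big).$$
Define
$$\mathcal V(g,k)=\Big(-\Omega\operatorname{tr}_gk,\ \Omega^2g^{ab}\big(\Gamma(g)-\Gamma(\bar g)\big)^i_{ab}\Big),\qquad V=\mathcal V(g,k)-\mathcal V(\hat g,\hat k).$$
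Our gauge condition is
$$\partial_tV=\kappa Y+F,\tag{2.4}$$
where $\kappa$ is a large constant and $F$ is a prescribed regular *source*.

For a spacetime vector field $X$ along $\Sigma_t$, let $\mathcal KX$ be the linearized data $u$ induced by $\mathcal L_X\eta$. Let $\mathcal V'$ be the linearization of $\mathcal V$ at $\eta$. Then $\mathscr L_0:=\mathcal V'\mathcal K$ equals $\bar\Delta$ up to bounded lower order terms. We fix $\kappa$ so large that $\mathscr L_0-\kappa$ is uniformly invertible on the weighted spaces.

Let $f$ denote any smooth function of $(t,y,h,Y)$ with uniformly bounded derivatives. Then $f\cdot(\dots)$ is a linear combination with such coefficients. Put $U=(u,Y,\bar\nabla Y)$. We use
$$R_{ij}=-\tfrac12g^{ab}\partial_a\partial_bg_{ij}+g_{a(i}\partial_{j)}(g^{bc}\Gamma^a_{bc})+O(|\partial g|^2)$$
in the ADM equations and obtain
$$\begin{aligned}\partial_th&=-2n\pi+\beta\cdot\bar\nabla h+f\cdot(Y,\bar\nabla Y),\\ \partial_t\pi&=-\tfrac n2g^{ab}\bar\nabla_a\bar\nabla_bh+\beta\cdot\bar\nabla\pi+f\cdot(\bar\nabla V,\bar\nabla^2Y,U,U^2)+\mathfrak f.\end{aligned}\tag{2.5}$$
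Computing $\partial_tV$ from the ADM equations and the constraints turns (2.4) into
$$\mathscr LY=f\cdot(\bar\nabla V,u,u^2)+F+\mathfrak f,\tag{2.6}$$
where
$$\mathscr L=\mathscr L_0-\kappa+f\cdot(M,h)\bar\nabla^2+f\cdot(M,u)\bar\nabla+f\cdot(M,u,u^2,\bar\nabla V).$$
In (2.6) the coefficients do not depend on $Y$, because the ADM equations are linear in the lapse and shift. If $\|u\|_{\mathcal B^q}+\|V\|_{\mathcal B^{q+0.6}}+M$ is small, the product rule shows that $\mathscr L:\mathcal B^r\to\mathcal B^{r-2}$ is uniformly invertible for $1\le r\le1.9$.

**Lemma 2.1.** *Regular vacuum data on $\Sigma_{t_0}$ that satisfy this smallness condition have a regular development in the gauge (2.4) on some interval $[t_0,t_0+\tau]$.*

*Proof.* The classical theory in the wave gauge relative to $\hat{\mathbf g}$ gives a regular development. We look for embeddings $\Phi_t$ of $\mathbb R^3$ into it. The map $\Phi_t\mapsto\mathcal V$ is a second order quasilinear elliptic operator. Also, $Y$ is affine in $\partial_t\Phi$, with coefficients depending on $(\Phi,\partial_y\Phi)$.

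Thus (2.4) is a linear elliptic system for $\partial_t\Phi$ whose coefficients involve two derivatives of $\Phi$. At $t_0$ its operator is $\mathscr L$, which is invertible. It is therefore an ordinary differential equation for $\Phi$ in $H^5$. If $\Phi\in H^j$, then $Y\in H^{j-1}$, so $V\in H^{j-1}$ and $\Phi\in H^{j+1}$. Hence the solution is regular. ∎

**Lemma 2.2.** *Suppose that $(u,V,Y)$ solves the linearization of (2.4)–(2.6) at $\eta$ on an interval of length at most $T$. Allow errors in $H^0$ in the equations for $V$ and $h$, and in $H^{-1}$ in the other two. Then*
$$\|u\|_{H^{-1}}+\|V\|_{H^0}+\|Y\|_{H^1}$$
*is bounded by $C_T$ times the sum of the initial norms of $u$ and $V$, $\sup\|F\|_{H^0}$, and the size of the errors.*

*Proof.* Equation (2.6) bounds $\|Y\|_{H^1}$ by $\|u\|_{H^{-1}}+\|V\|_{H^0}$ and the inhomogeneous terms. Insert this into (2.4) and into the $H^0\times H^{-1}$ energy estimate for the wave system (2.5). Then apply Grönwall's inequality. ∎

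## 3. Main theorem

### 3.1. Main norms and statement

Set
$$\mathcal N_p(t)=\|u(t)\|_{\mathcal B^p}+\|V(t)\|_{\mathcal B^{p+0.6}}.$$
On a slab $[t_0,t_0+T]$, set
$$\mathcal F_p=\sup_t\|(F,\partial_tF)\|_{\mathcal B^{p+0.6}}+Me^{-t_0/2},\qquad \mathcal D_p=\mathcal N_p(t_0)+\mathcal F_p .$$
Constants written $C$ are independent of $T$, while $C_T$ may depend on it. No constant depends on $t_0$.

**Theorem 3.1.** *Under the hypotheses of Theorem 1.2, the future of the initial slice in the maximal development is $[0,\infty)\times\mathbb R^3$, and it is future causally geodesically complete. For some $c_0=c_0(s)>0$,*
$$\mathcal N_q(t)+\|\mathbf g-\eta\|_{L^\infty(\Sigma_t)}\lesssim\varepsilon_0e^{-c_0t}.$$

### 3.2. Initial estimates

**Theorem 3.2.** *After a change of coordinates on $\Sigma_0$, the data are regular and $\mathcal N_q(0)\lesssim\varepsilon_0$.*

*Proof.* On $\Sigma_0$ we have $\bar g=\langle x\rangle^{-2}e$ and $m\simeq\langle x\rangle^N$. So our weights are those of Definition 1.1. Pass from $r_S$ to $r$ outside a fixed ball. This preserves the weighted spaces. It also makes $(g_M-\hat g,\hat k)$ smooth, compactly supported and $O(M)$. Thus $\|u\|_{H^q}\lesssim\varepsilon_0$. The first component of $V$ is $O(M)$ in every $H^j$, because $\operatorname{tr}k=0$.

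Next solve
$$(\langle x\rangle^2\Delta_g-\kappa)\psi=-\langle x\rangle^2(\Delta_g-\Delta_{\hat g})x,$$
increasing $\kappa$ if necessary. The solution is regular and $\|\psi/\langle x\rangle\|_{H^{q+2}}\lesssim\varepsilon_0$. Since $q+2>\frac52$, the map $x'=x+\psi$ is a diffeomorphism. The usual composition estimates give $\|u\|_{H^q}\lesssim\varepsilon_0$ in the new coordinates. Finally,
$$\langle x\rangle^2(\Delta_gx'-\Delta_{\hat g}x)=\kappa\psi.$$
Hence the new $V^i$ involves only undifferentiated $h$ and $\psi$, and it is $O(\varepsilon_0)$ in $H^{q+1}$. ∎

### 3.3. Main intermediate results

**Theorem 3.3.** *Fix $T\ge1$, and let $\varepsilon$ be sufficiently small depending on $T$. Suppose that the data and the source are regular and that $\mathcal D_q+M\le\varepsilon^2$. Then a regular solution exists on $[t_0,t_0+T]$. It satisfies*
$$\mathcal N_p(t)+\|Y\|_{\mathcal B^{p+1.4}}+\|\partial_tY\|_{\mathcal B^{p+0.4}}\le C_T\mathcal D_p,\qquad \|\partial\mathbf h\|_{L^2_tL^\infty}\le C_T\mathcal D_{q'},\tag{3.1}$$
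*and, for every $\mu\ge1$,*
$$\mu^p\|A_\mu u(t)\|_{H^0}\le Ce^{t_0-t}\mathcal N_p(t_0)+C_T(\varepsilon^{1/2}+\mu^{-0.1})\mathcal D_p.\tag{3.2}$$

This is proved in Sections 4–6.

**Theorem 3.4.** *There are $T\ge4$ and $\varepsilon>0$ with the following property. If the data on $\Sigma_{t_0}$ are regular and $\mathcal N_q(t_0)+M\le\varepsilon^3$, there is a regular source $F$, supported in the interior of the slab, such that for both values of $p$*
$$\mathcal D_p\le C_T\big(\mathcal N_p(t_0)+Me^{-t_0/2}\big),\qquad \mathcal N_p(t_0+T)\le\tfrac12\mathcal N_p(t_0)+C_TMe^{-t_0/2}.$$

This is proved in Section 7.

### 3.4. Proof of the main theorem

Start from Theorem 3.2 and apply Theorem 3.4 on the slabs $[jT,(j+1)T]$. By induction,
$$\mathcal N_p(jT)\le C_T2^{-j}\big(\mathcal N_p(0)+M\big).$$
The smallness hypothesis therefore persists if $\varepsilon_0\ll\varepsilon^3$. The sources vanish near the times $jT$, so the solutions join smoothly.

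Now (3.1) with $p=q$ gives the estimate in Theorem 3.1. With $p=q'$ it gives
$$\int_0^\infty\big\|\partial_t(\Omega^{-2}\mathbf g-\bar{\mathbf g})\big\|_{L^\infty(\Sigma_t)}\,dt<\infty.\tag{3.3}$$
The remaining assertions follow from Proposition 8.1. Reversing time gives Theorem 1.2. ∎

## 4. Bootstrap assumptions and first consequences

In Sections 4–6, implicit constants may depend on $T$. Consider a regular solution on $I=[t_0,t_*]\subset[t_0,t_0+T]$, and put $\mathcal E_p=\sup_I\mathcal N_p+\mathcal F_p$. We assume
$$\mathcal E_q+M\le\varepsilon,\qquad \|u\|_{L^2(I;C^{-\delta})}\le\varepsilon,\tag{4.1}$$
where $C^{-\delta}=B^{-\delta}_{\infty,\infty}$ carries no weight. Define
$$b(t)=1+\varepsilon^{-1}\|u(t)\|_{C^{-\delta}},\qquad b_\lambda=\min(b\lambda^\delta,\lambda^{0.54}),\qquad e_\lambda=\mathcal E_p\lambda^{-p}.$$
Then $\int_Ib^2\,dt\lesssim1$.

Inverting $\mathscr L$ gives $\|Y\|_{\mathcal B^{1.9}}\lesssim\mathcal E_q$. Now move the zeroth order terms of $\mathscr L-\mathscr L_0+\kappa$ to the right of (2.6), and use $\|u^2\|_{\mathcal B^{p-0.54}}\lesssim\varepsilon\mathcal E_p$. This gives
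$$\|Y\|_{\mathcal B^{p+1.4}}\lesssim\mathcal E_p.\tag{4.2}$$

### 4.1. Charts and schematic notation

Cover $\Sigma_{t_0}$ by a uniformly locally finite family of normal charts. Rescale them so that they are defined on the ball $B_5$ and the balls $B_1$ still cover. We keep these charts for all $t\in I$, call their coordinates $x$, and write $\partial$ for a spacetime derivative. In each chart we divide $\mathbf g$ by the value of $\Omega^2$ at the centre.

Each perturbation is multiplied by a cutoff supported in $B_4$ and equal to $1$ on $B_3$. Inside coefficients we use a wider cutoff. Tensors thus become functions on a disjoint union of copies of $\mathbb R^3$, where we put
$$\|\phi\|_2^2=\sum_jm_j^2\|\phi^{(j)}\|_{L^2}^2,\qquad \|\phi\|_\infty=\sup_j\|\phi^{(j)}\|_{L^\infty}.$$
Here $m_j\ge1$ is the value of $m$ at the $j$-th centre.

Let $\phi_\lambda=P_\lambda\phi$, for $\lambda=1,2,4,\dots$, be the spatial Littlewood–Paley pieces, and let $\tau_z\phi=\phi(\cdot-z)$. A *standard multiplier* of frequency $\lambda$ has symbol $\sigma(\xi/\lambda)$, with $\sigma$ in a bounded subset of $C_c^\infty(\mathbb R^3\setminus0)$.

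We define two classes by the following bounds, required for both values of $p$:
$$\mathcal W:\ \|\phi_\lambda\|_2\lesssim e_\lambda,\ \ \|\phi_\lambda\|_\infty\lesssim\varepsilon b_\lambda;\qquad\quad \mathcal G:\ \|\phi_\lambda\|_2\lesssim\min(b\lambda^{-0.6},\lambda^{-0.4})\,e_\lambda .$$
By Bernstein's inequality, $U\in\mathcal W$ and $\mathcal G\subset\mathcal W$. Also $\|\phi_\lambda\|_\infty\lesssim\varepsilon b\lambda^{-0.06}$ for $\phi\in\mathcal G$.

**Lemma 4.1.** *Both classes are stable under multiplication by $f$. Let $\phi,\phi'\in\mathcal W$ and $Z\in\mathcal G$, and let $\mathsf M$ be standard of frequency $\lambda$. Then*
$$\|(f\phi\phi')_\lambda\|_2\lesssim\varepsilon b_\lambda e_\lambda,\qquad \|(fZ\phi)_\lambda\|_2\lesssim\varepsilon b^2e_\lambda,\qquad \|(f\phi\,\partial_x\phi')_\lambda\|_2\lesssim\min(b\lambda^{1.4},\lambda^{1.6})e_\lambda,$$
$$\lambda\|[f,\mathsf M]\phi\|_2+\|[f,\mathsf M]\partial_x\phi\|_2\lesssim b_\lambda e_\lambda,\qquad \|[f,\mathsf M]\phi\|_\infty\lesssim\varepsilon b^2\lambda^{-0.44}.$$

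*Proof.* Up to a smooth function, $\|f_\lambda\|_2\lesssim e_\lambda/\lambda$ and $\|f_\lambda\|_\infty\lesssim b_\lambda/\lambda$. In particular, $f$ is a multiplier on $C^{-\delta}$ and on $\mathcal B^r$ for $|r|<1.96$.

Expand each product dyadically and put the lower frequency in $L^\infty$. In the commutators, also use $|f(x)-f(x-z)|\lesssim\lambda^{-1}b_\lambda(1+\lambda|z|)$. This covers everything except $P_\lambda(\phi_\mu\partial_x\phi'_{\mu'})$ with $\mu\simeq\mu'\gtrsim\lambda$. Bernstein's inequality from $L^1$ bounds that term by $\lambda^{3/2}\mu^{0.04}e_\mu$. Since $\|\phi_\mu\|_{L^6}\lesssim b\mu^{-0.13}$, Bernstein's inequality from $L^{3/2}$ bounds it by $b\lambda^{1/2}\mu^{0.87}e_\mu$. Both bounds are summable in $\mu$. ∎

### 4.2. The transverse part of the metric

Let $\Pi$ be the Fourier multiplier that projects each index of a symmetric tensor onto $\xi^\perp$, using the Euclidean metric of the chart. Put
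$$\gamma=n^2g^{-1},\qquad \mathfrak m=n^2\mathbf g^{-1},\qquad L=\mathfrak m^{\alpha\beta}\partial_\alpha\partial_\beta,\qquad Q_0(\phi,\phi')=\mathfrak m^{\alpha\beta}\partial_\alpha\phi\,\partial_\beta\phi',$$
$$H=(1-P_1)\Pi(\gamma-\hat\gamma),\qquad w=(1-P_1)\Pi h .$$
Thus $\mathfrak m^{00}=-1$, $\mathfrak m^{0a}=\beta^a$ and $\mathfrak m^{ab}=\gamma^{ab}-\beta^a\beta^b$. We set $H^{0\alpha}=0$.

**Lemma 4.2.** *The quantities $h$, $V$, $Y$, $\partial Y$, $\partial(\gamma-\hat\gamma-H)$ and $\partial\ell$, where $\ell=\log(\det g/\det\hat g)$, belong to $\mathcal G$. Moreover $\partial h,\partial H\in\mathcal W$.*

*Proof.* The claim is immediate for $h$, $V$ and $Y$. For $\partial_xY$, repeat the proof of (4.2) using Lemma 4.1.

Differentiating (2.6) and using (2.4) and (2.5) gives
$$\mathscr L\partial_tY=f\cdot(U,\bar\nabla U,U^2,U\bar\nabla U,U^3,F,\bar\nabla F,\partial_tF)+\text{terms linear in }\mathfrak f,\partial_t\mathfrak f.$$
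The right side is $O(b\mathcal E_p)$ in $\mathcal B^{p-1.4}$ and $O(\mathcal E_p)$ in $\mathcal B^{p-1.6}$. Hence $\partial_tY\in\mathcal G$.

The Hamiltonian constraint and the trace of the equation for $\partial_tg$ read
$$g^{ab}\partial_a\partial_b\ell=f\cdot(\partial_xV,u,u^2)+\mathfrak f,\qquad \partial_t\ell=f\cdot(V,Y,\partial_xY,\partial_x\ell).$$
Thus $\partial\ell\in\mathcal G$. From $\partial_ag^{ab}=-g^{cd}\Gamma^b_{cd}-\frac12g^{ab}\partial_a\log\det g$ we get
$$\partial_a(\gamma-\hat\gamma)^{ab}=f\cdot(V,\partial_x\ell,\partial_xY,Y,h).$$
This belongs to $\mathcal G$, and its time derivative belongs to $\langle D_x\rangle\mathcal G$. Away from frequency zero, $1-\Pi$ is an operator of order $-1$ composed with the divergence. This proves the claim for $\gamma-\hat\gamma-H$. The last assertion follows from (2.5). ∎

Let $\nabla$ be the connection that $\eta$ induces on tensors tangent to the slices.

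**Lemma 4.3.** *On $B_3$ we have*
$$Lh_{ij}+(E^\alpha\partial_\alpha h)_{ij}=\partial_iZ_j+\partial_jZ_i+Q_{ij}+\mathcal R_{ij},\tag{4.3}$$
*where $Z\in\mathcal G$ and $\|\mathcal R_\lambda\|_2\lesssim b^2(\varepsilon+\lambda^{-0.6})e_\lambda$. The $E^\alpha$ are smooth, and $\bar{\mathbf g}^{\alpha\beta}\partial_\alpha\partial_\beta+E^\alpha\partial_\alpha$ equals $\Omega^2\Box_\eta^\nabla$ up to order zero.*

*The term $Q$ is a sum of terms $f\,\partial H\,\partial H$. In each of them, either the two derivatives form $Q_0$, or each derivative index is free or contracted directly with an index of $H$.*

*Proof.* Let $\hat D$ be the connection of $\hat{\mathbf g}$, and let $\Gamma_\nu=\mathbf g^{\alpha\beta}(\hat D_\alpha\mathbf h_{\beta\nu}-\frac12\hat D_\nu\mathbf h_{\alpha\beta})$. The vacuum equations are
$$\mathbf g^{\alpha\beta}\hat D_\alpha\hat D_\beta\mathbf h_{\mu\nu}=\hat D_\mu\Gamma_\nu+\hat D_\nu\Gamma_\mu+(\mathbf g^{-1}*\mathbf g^{-1}*\hat D\mathbf h*\hat D\mathbf h)_{\mu\nu}+f\mathbf h+\mathfrak f,$$
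where $*$ denotes contractions. By Lemma 4.2,
$$\hat D_\alpha\mathbf h_{\mu\nu}=-n^{-2}\mathbf g_{\mu a}\mathbf g_{\nu b}\,\partial_\alpha H^{ab}+\mathcal G.$$
Also $\Gamma\in\mathcal G$, since $\Gamma$ involves only the divergence of $\mathbf g^{-1}$ and the derivative of $\det\mathbf g$.

Substitute this into the quadratic term. A derivative index that was contracted through $\mathbf g^{-1}$ with an index of $\mathbf h$ becomes directly contracted with an index of $H$. Now multiply by $n^2$ and take spatial components. The remaining terms have the form $\mathcal G$, $f\,\mathcal G\,\mathcal W$ or $Mf\,\mathcal W$, and Lemma 4.1 applies. ∎

**Lemma 4.4.** *For $\lambda\ge4$ and $K\in\{h,H\}$,*
$$\partial_\alpha K_\lambda=\int f_{\lambda,z}\,\tau_z\partial_\alpha w_\lambda\,dz+r_\alpha .$$
*The $f_{\lambda,z}$ are coefficients of type $f$ that do not depend on $\alpha$. They have size $O(\lambda^3\langle\lambda z\rangle^{-j})$ for every $j$. The remainder satisfies*
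$$\|r\|_2\lesssim\min(b\lambda^{-0.6},\lambda^{-0.4})e_\lambda,\qquad \|r\|_\infty\lesssim\varepsilon b^2\lambda^{-0.06}.$$

*Proof.* We have $\partial h=S\,\partial H+\mathcal G$, where $SK=-n^{-2}gKg$. By Lemma 4.1, $\partial h_\lambda=S\,\partial H_\lambda+r$.

The operator $S$ is negative definite, so $\Pi(\xi)S$ is invertible on the range of $\Pi(\xi)$. Freeze $S$ at the point $(t,x)$. Apply the multiplier $(\Pi S)^{-1}\Pi$, cut off to $|\xi|\simeq\lambda$, and evaluate at $(t,x)$. It maps $S\,\partial H_\lambda$ to $\partial H_\lambda$, and it depends on $h_\lambda$ only through $w_\lambda$. Freezing causes a relative error $O(b_\lambda/\lambda)$. ∎

**Lemma 4.5.** *Let $v=\tau_zw_\lambda$, where $\lambda|z|\le R$ and $1\le R\lesssim\lambda^{0.144}$. For $j\le2$,*
$$\|\partial^jv\|_2\lesssim\lambda^{j-1}e_\lambda,\qquad \|\partial^jv\|_\infty\lesssim\varepsilon\lambda^{j-1}b_\lambda,\qquad \|Lv\|_2\lesssim Rb_\lambda e_\lambda,\qquad \|Lv\|_\infty\lesssim\varepsilon b^2\lambda^{0.82}.$$
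*The same bounds hold for $\lambda^{-1}\partial_xv$.*

*Proof.* Taking the cutoff into account, $Lh_{ij}=\partial_iZ_j+\partial_jZ_i+\mathcal W+f\mathcal W\mathcal W$ on all of $\mathbb R^3$. The projection $\Pi$ annihilates $\partial_iZ_j+\partial_jZ_i$. Lemma 4.1 then gives $\|Lw_\lambda\|_2\lesssim b_\lambda e_\lambda$.

Truncate $\mathfrak m$ at frequency $\lambda$ and apply Bernstein's inequality with $p=q$. This gives $\|Lw_\lambda\|_\infty\lesssim\varepsilon b_\lambda\lambda^{0.54}$. These two bounds control $\partial_t^2w_\lambda$. Translation adds the term $(\mathfrak m-\tau_z\mathfrak m)\partial^2v$, and $|\mathfrak m-\tau_z\mathfrak m|\lesssim Rb_\lambda/\lambda$. ∎

### 4.3. Strichartz estimates

We use Tataru's theorem [Ta], combined with Bernstein's inequality, in the following form. Let $\tilde{\mathfrak m}$ be uniformly hyperbolic on $J\times\mathbb R^3$, with $\tilde{\mathfrak m}^{00}=-1$ and
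$$\|\partial\tilde{\mathfrak m}\|_{L^1L^\infty}+|J|\,\|\partial^2\tilde{\mathfrak m}\|_{L^1L^\infty}\le1.$$
If $v$ has frequency $\lambda$ and $r>2$, then
$$\|\partial v\|_{L^rL^\infty}\lesssim\lambda^{\frac32-\frac1r}\Big(\|\partial v(\min J)\|_{L^2}+\|\tilde{\mathfrak m}^{\alpha\beta}\partial_\alpha\partial_\beta v\|_{L^1L^2}\Big).\tag{4.4}$$
By Minkowski's inequality, (4.4) also holds on the union of the charts.

**Proposition 4.6.** *We have $\|u\|_{L^2C^{-\delta}}\lesssim\mathcal E_q$ and $\|(u,\partial\mathbf h)\|_{L^2L^\infty}\lesssim\mathcal E_{q'}$.*

*Proof.* Extend $\mathfrak m$ by constants in time. Mollify it in spacetime at the scale $\lambda^{-25/34}$ to obtain $\tilde{\mathfrak m}$. With $\Lambda=\lambda^{8/17}$ we have
$$\|\partial\tilde{\mathfrak m}\|_{L^1L^\infty}+\lambda\|\mathfrak m-\tilde{\mathfrak m}\|_{L^1L^\infty}\lesssim\Lambda,\qquad \|\partial^2\tilde{\mathfrak m}\|_{L^1L^\infty}\lesssim\Lambda^2 .$$
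By Lemma 4.5, $\|\tilde{\mathfrak m}\partial^2w_\lambda\|_{L^1L^2}\lesssim\Lambda e_\lambda$. We can therefore split $I$ into $O(\Lambda)$ intervals on which (4.4) applies with source $O(e_\lambda)$. Summing with $r=2.02$ gives
$$\|\partial w_\lambda\|_{L^2L^\infty}\lesssim\lambda^{\frac32-\frac9{17r}}e_\lambda\lesssim\lambda^{1.238}e_\lambda .$$
Lemma 4.4 and (2.5) transfer this bound to $u_\lambda$ and $\partial\mathbf h_\lambda$. The remainders contribute $O(\lambda^{1.1}e_\lambda)$ by Bernstein's inequality. Finally, $1.238-q<\delta$ and $1.238<q'$. ∎

## 5. Trilinear estimates

### 5.1. Null forms

Fix $\chi_0\in C_c^\infty(B_2)$ equal to $1$ on $B_1$, and write
$$\int\cdot\;d\varsigma=\sum_jm_j^2\int_I\int_{\mathbb R^3}\cdot\;\chi_0\,dx\,dt.$$
Terms supported outside $B_3$ reach $B_2$ only through rapidly decaying kernels. They contribute $O(\lambda^{-\infty})$ at frequency $\lambda$, and we omit them.

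For a function $c$, let $\|c\|_{\mathcal A}$ be the infimum of all $K\ge\sup|c|$ such that, for every dyadic $\lambda$, some $c^\lambda$ satisfies
$$|c^\lambda|\le K,\qquad |\partial c^\lambda|+\lambda|c-c^\lambda|\le Kb(t)\lambda^{0.57}.$$
This defines an algebra that contains every $f$. Moreover,
$$|c-\tau_zc|\lesssim\|c\|_{\mathcal A}\,b\lambda^{-0.43}(1+\lambda|z|).\tag{5.1}$$

A *piece* of frequency $\lambda$ is a function $\mathsf M\tau_zK_\lambda$, where $K$ is a component of $h$, $H$ or $w$ and $\mathsf M$ is standard. A *wave* is a first derivative of a piece. It is *pure* if it is a component of $\partial_\alpha\tau_zw_\lambda$. Note that $\lambda$ times a piece is a sum of waves.

**Definition 5.1.** A *null form* with frequencies $\lambda_1,\lambda_2,\lambda_3$ is an integral of one of the two types
$$\frac1{\lambda_l\lambda_{l'}}\int c\;\partial_a^{(l)}\partial_b^{(l')}(\phi_1\phi_2\phi_3)^{ab}\,d\varsigma,\qquad\qquad \int c\,Q_0(v_1,v_2)\,\phi_3\,d\varsigma .$$
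Here the $v_i$ are pieces and the $\phi_i$ are waves, or tensors of waves. The derivative $\partial^{(l)}$ acts on the $l$-th factor only. Each of the summed indices $a,b$ belongs to a factor that is divergence free in that index.

Let $\nu\le\mu'\le\mu$ be the three frequencies in increasing order, and let $R_\nu=\nu^{0.144}$. The form is *admissible* if its translations satisfy $\lambda_i|z_i|\le R_\nu/4$.

**Theorem 5.2.** *Every admissible null form is $O(\varepsilon\nu^{-0.003}\|c\|_{\mathcal A}\,e_{\mu'}e_\mu)$.*

We call a quantity of this size *acceptable*. Putting the lowest frequency in $L^\infty$ gives the *trivial bound*
$$\varepsilon\nu^\delta e_{\mu'}e_\mu\int_Ib\,\|c(t)\|_\infty\,dt.\tag{5.2}$$
It settles the case of bounded $\nu$, and it has three further consequences.

* If $\mu>16\mu'$, only frequencies $\simeq\mu$ of $\chi_0c$ contribute, and the form is acceptable by (5.1). We call the other triples *balanced*.
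* We may truncate a coefficient at a frequency $\gtrsim\nu$, or commute it with a standard multiplier. The error is $O(\varepsilon\nu^{-0.15}\|c\|_{\mathcal A}e_{\mu'}e_\mu)$.
* Suppose we average over translations against a kernel that decays rapidly for $\lambda_i|z_i|\gg\nu^{1/7}$. Then the region $\lambda_i|z_i|\gtrsim R_\nu$ is acceptable, because $\frac17<0.144$.

Let $\mathfrak q_\nu$ be the least constant such that
$$\frac1{\lambda_1\lambda_2}\Big|\int c\,Q_0(\phi_1,\phi_2)\,\phi_3\,d\varsigma\Big|\le\mathfrak q_\nu\|c\|_{\mathcal A}\,e_\mu^2\tag{5.3}$$
for all balanced triples of pure waves, in any order, with lowest frequency $\nu$ and $\lambda_i|z_i|\le R_\nu$. Put $\mathfrak S=\sum_\nu\nu^{1/7}\mathfrak q_\nu$. This sum is finite because the solution is regular.

### 5.2. Reduction to $Q_0$

**Lemma 5.3.** *Let $\sigma(\xi,\xi',\zeta)$ be smooth and compactly supported, with $|\xi|,|\xi'|\simeq1$ on its support. For $0<\vartheta\lesssim1$, the inverse Fourier transform $K(z_1,z_2)$ of $\sigma(\xi,\xi',\vartheta^{-1}\xi\times\xi')$ satisfies*
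$$\int(1+\vartheta|z|)^j|K|\,dz\lesssim_j\vartheta^{-1}\qquad\text{for every }j.$$

*Proof.* Symbols of this type have $L^2$ norm $O(\vartheta)$, and their class is preserved by $\vartheta\partial_\xi$ and $\vartheta\partial_{\xi'}$.

The class is also preserved by $\vartheta\,\partial_\xi\times\partial_{\xi'}$. Indeed, for every $v\in\mathbb R^3$,
$$(\xi'\times v)\times(v\times\xi)=\big(v\cdot(\xi\times\xi')\big)v.$$
So the term of $\partial_\xi\times\partial_{\xi'}$ with two $\zeta$-derivatives of $\sigma$ is $\vartheta^{-1}(\zeta\cdot\partial_\zeta)\partial_\zeta\sigma$.

By Plancherel, $\|(1+\vartheta|z|+\vartheta|z_1\times z_2|)^jK\|_{L^2}\lesssim\vartheta$. The set $\{|z|+|z_1\times z_2|\le r\}$ has volume $O(r^4)$. The Cauchy–Schwarz inequality now gives the claim. ∎

**Proposition 5.4.** *Up to an acceptable error, an admissible null form is $O(\nu^{1/7}\mathfrak q_\nu\|c\|_{\mathcal A}e_{\mu'}e_\mu)$.*

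*Proof.* We may assume that the triple is balanced. For the second type, insert Lemma 4.4 and write the multipliers as averages of translations. The remainders are acceptable and the main terms have the form (5.3). For the first type, order the factors so that $\lambda_1=\nu$.

**Step 1. The double null structure.** A divergence-free factor with frequency $\xi_k$ is the curl of its image under a multiplier of order $-1$. Contracting it with $\xi_l$ produces a component of $\xi_l\times\xi_k/\lambda_k$. This vanishes if $k=l$. Otherwise $\lambda_k\lambda_l\gtrsim\nu\mu$, and
$$\xi_l\times\xi_k=\pm\xi_1\times\xi_2+O(\mu)(\xi_1+\xi_2+\xi_3).$$
The factor $\xi_1+\xi_2+\xi_3$ is a derivative on $\chi_0c$, which we truncate at frequency $\nu$. Its contribution is acceptable.

After inserting Lemma 4.4, we are left with
$$\int c\,\mathsf N(\phi_1,\phi_2)\,\phi_3\,d\varsigma .$$
Here the $\phi_i=\partial_{\alpha_i}v_i$ are pure, with $\lambda_i|z_i|\le R_\nu/2$. The symbol of $\mathsf N$ is $\zeta_i\zeta_j$, where $\zeta=\xi_1\times\xi_2/(\lambda_1\lambda_2)$.

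Let $\theta=\nu^{-1/7}$. Let $D(\zeta)=\det\gamma\cdot\gamma^{-1}(\zeta,\zeta)$, with $\gamma$ evaluated at $(t,x)$. We split
$$\zeta_i\zeta_j=\zeta_i\zeta_j\varphi(|\zeta|/\theta)+\frac{\zeta_i\zeta_j\big(1-\varphi(|\zeta|/\theta)\big)}{D(\zeta)}\,D(\zeta).\tag{5.4}$$

**Step 2. Small angles.** Decompose $\phi_2$ into sectors of angle $\theta$. On each sector, the first symbol in (5.4) is $\theta^2$ times a bump function adapted to boxes of size $\lambda_i\times(\theta\lambda_i)^2$. Its kernel therefore has mass $O(\theta^2)$.

The output lies within $O(\theta\mu)$ of the axis of the sector. These sets overlap boundedly at frequency $\simeq\mu$, which is the frequency of $\chi_0c\,\phi_3$ after truncation. By Cauchy–Schwarz over the sectors, this part is $O(\varepsilon\theta^2\nu^\delta\|c\|_{\mathcal A}e_\mu^2)$. This is acceptable, since $\frac27-\delta>0.003$.

**Step 3. Large angles.** Decompose the quotient in (5.4) dyadically in $|\zeta|\gtrsim\theta$. Apply Lemma 5.3 to each part and to its $\gamma$-derivatives. The quotient is then an average of translations with coefficients in $\mathcal A$. Its total mass is $O(\theta^{-1})$, and it decays rapidly for $\lambda_i|z_i|\gg\theta^{-1}$. It remains to treat the differential operator $D$.

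Let $\Xi_i=(\tau_i,\xi_i)$, $\tilde\tau_i=\tau_i-\beta\cdot\xi_i$ and $\mathfrak m_{ij}=\mathfrak m(\Xi_i,\Xi_j)$. Modulo the ideal generated by $\mathfrak m_{11}$ and $\mathfrak m_{22}$,
$$D(\xi_1\times\xi_2)=\gamma(\xi_1,\xi_1)\gamma(\xi_2,\xi_2)-\gamma(\xi_1,\xi_2)^2\equiv-\mathfrak m_{12}\big(\tilde\tau_1\tilde\tau_2+\gamma(\xi_1,\xi_2)\big).$$
Multiply by $\Xi_{1\alpha_1}\Xi_{2\alpha_2}$ and perform Euclidean division in $\tau_1$ and $\tau_2$. We obtain
$$\Xi_{1\alpha_1}\Xi_{2\alpha_2}D(\xi_1\times\xi_2)=\mathfrak m_{12}\,r_0+\mathfrak m_{11}\,r_1+\mathfrak m_{22}\,r_2 .$$
Each term has bidegree $(3,3)$ and degree at most two in each $\tau_i$. The polynomial $r_0$ has degree at most one in each $\tau_i$.

The first term gives forms (5.3). The other two contain $L\partial_xv_1$ or $L\partial_xv_2$. By Lemma 4.5 they contribute
$$O\big(\varepsilon(\nu^{-0.18}+R_\nu\nu^{2\delta-1})\|c\|_{\mathcal A}e_\mu^2\big).$$
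This remains acceptable after multiplication by $\theta^{-1}$. ∎

### 5.3. Expansion of the nonlinear terms

**Lemma 5.5.** *Let $\mathsf M$ be a standard multiplier of frequency $\lambda$ composed with $\tau_z$, where $|z|\lesssim\lambda^{-1/2}$. Put $R=1+\lambda|z|$, and let $\phi$ be a wave of frequency $\lambda'$. Consider*
$$\int c\,\phi\cdot[\mathfrak m^{\alpha\beta}-\bar{\mathbf g}^{\alpha\beta},\mathsf M]\partial_\alpha\partial_\beta h\,d\varsigma\qquad\text{and}\qquad\int c\,\phi\cdot\mathsf MQ\,d\varsigma,$$
*where in the second integral $\mathsf M^*\phi$ is a divergence-free symmetric tensor.*

*Up to $O(\varepsilon R\|c\|_{\mathcal A}e_\lambda e_{\lambda'})$, each integral is a sum over $\max(\lambda_1,\lambda_2)\gtrsim\lambda$ of averages of null forms. These forms have coefficient $fc$ and frequencies $\lambda_1,\lambda_2,\lambda'$, and each average has mass $O(R)$. Apart from rapidly decaying tails, a factor of frequency $\lambda_i$ receives a further translation of size $O(R/\lambda_i)$.*

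*Proof.* By Lemma 4.2, $\partial(\mathfrak m-\bar{\mathbf g}^{-1}-H)$ belongs to $\mathcal G$, up to a smooth term of size $O(M)$. As in Lemma 4.1, the corresponding commutator is $O(\varepsilon Rb^2e_\lambda)$ in $L^2$. There remain the terms $[H^{ab}_{\lambda_1},\mathsf M]\partial_a\partial_bh_{\lambda_2}$.

Suppose first that $\lambda_1\lesssim\lambda\simeq\lambda_2$. If $K$ is the kernel of $\mathsf M$, the term equals
$$\int_0^1\!\!\int K(z')\,z'^j\;\tau_{sz'}\partial_jH^{ab}_{\lambda_1}\;\tau_{z'}\partial_a\partial_bh_{\lambda_2}\,dz'\,ds .$$
This has the required form, since $\int\lambda|z'||K|\,dz'\lesssim R$.

In the other cases we treat the two halves of the commutator separately. Each vanishes unless $\lambda_1\gtrsim\max(\lambda,\lambda_2)$. The half $H_{\lambda_1}\mathsf M\partial^2h_{\lambda_2}$ already gives a null form.

In $\mathsf MQ$, the terms with $\lambda_1,\lambda_2\ll\lambda$ require $f$ to have frequency $\simeq\lambda$. They are $O(\varepsilon b^2\lambda^{2\delta-1}e_\lambda)$ in $L^2$.

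The remaining terms $f\partial H_{\lambda_1}\partial H_{\lambda_2}$ and $H_{\lambda_1}\partial^2h_{\lambda_2}$ have total $L^2$ norm $O(\varepsilon b\lambda^\delta e_\lambda)$. For these we move $\mathsf M$ onto $\phi$. By (5.1), $[\mathsf M^*,\chi_0c]$ has norm $O(Rb\lambda^{-0.43}\|c\|_{\mathcal A})$, so the error is of the stated size. The main terms are null forms by Lemma 4.3, because every free derivative index is now contracted with $\mathsf M^*\phi$. ∎

### 5.4. The recursion

**Proposition 5.6.** *We have $\mathfrak q_\nu\lesssim\varepsilon\nu^{-0.146}(1+\mathfrak S)$.*

*Proof.* Normalize $\|c\|_{\mathcal A}=1$. In this proof we discard terms that are $O(\varepsilon\nu^{-0.15}e_\mu^2)$. In particular, we may replace $c$ by $P_{\le\nu}c^\nu$, so that $|\partial c|\lesssim b\nu^{0.57}$.

**Step 1. Integration by parts.** Let $\Box=\partial_\alpha\mathfrak m^{\alpha\beta}\partial_\beta$. Since $H$ is divergence free, $\Box=L+O(b)\partial$. We have
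$$2\phi_3Q_0(\phi_1,\phi_2)=\partial_\alpha J^\alpha+\phi_1\phi_2\Box\phi_3-\phi_2\phi_3\Box\phi_1-\phi_1\phi_3\Box\phi_2,$$
$$J^\alpha=\mathfrak m^{\alpha\beta}\big(\phi_3\partial_\beta(\phi_1\phi_2)-\phi_1\phi_2\partial_\beta\phi_3\big).$$
The weighted $L^1$ norm of $J$ is $O(\varepsilon\mu b_\nu e_\mu^2)$, and $\lambda_1\lambda_2\gtrsim\nu\mu$. The boundary terms in (5.3) are therefore $O(\varepsilon\nu^{-0.46}e_\mu^2)$. The terms with $\partial(\chi_0c)$ or $\Box-L$ can also be discarded.

Relabel the waves so that $\lambda_1=\nu$. It remains to bound
$$\frac1{\nu\mu}\int c\,\phi_i\phi_j\,L\phi_k\,d\varsigma,\qquad\{i,j,k\}=\{1,2,3\}.$$
With $\phi_k=\partial_\alpha v_k$, we write
$$L\phi_k=\partial_\alpha Lv_k-(\partial_\alpha\mathfrak m)\,\partial^2v_k,$$
and integrate the first term by parts. The boundary terms and the terms with $\partial(\chi_0c)$ are estimated as before.

**Step 2. The case $k=1$.** By Lemma 4.5, the term with $Lv_1$ is $O(\varepsilon\nu^{-0.18}e_\mu^2)$. In the other term only frequencies $\lesssim\mu$ of $\chi_0\partial\mathfrak m$ contribute, so it is $O(\varepsilon\nu^{2\delta-1}e_\mu^2)$.

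**Step 3. The case $k=2$.** The case $k=3$ is identical. When $\partial_\alpha$ falls on $\phi_1$, we get $O(\varepsilon R_\nu\nu^{2\delta-1}e_\mu^2)$.

When it falls on $\phi_3$, we use $\partial_t^2v_3=f\,\partial_x\partial v_3-Lv_3$ if necessary. The term with $Lv_2\,Lv_3$ is $O(\varepsilon\nu^{-0.46}R_\nu^2\mu^{2\delta-1}e_\mu^2)$. We are left with
$$\int c'\phi\,Lv_2\,d\varsigma\qquad\text{and}\qquad\frac1\mu\int c'\phi\,(\partial\mathfrak m)\,\partial^2v_2\,d\varsigma,\tag{5.5}$$
where $\phi$ is a wave of frequency $\simeq\mu$ and $c'=fc\,\phi_1/\nu$.

The new coefficient is small:
$$\|c'(t)\|_\infty\lesssim\varepsilon b\nu^{-0.72},\qquad \|c'\|_{\mathcal A}\lesssim\varepsilon\nu^{-0.29}.$$
For the second bound, approximate $c\phi_1/\nu$ by $0$ when $\lambda<\nu$ and by itself when $\lambda\ge\nu$.

Write $v_2=\mathsf Mh$, where $\mathsf M$ is a component of $\tau_{z_2}P_{\lambda_2}\Pi$. By (4.3),
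$$Lv_2=\mathsf MQ+[\mathfrak m-\bar{\mathbf g}^{-1},\mathsf M]\partial^2h+O_{L^2}(R_\nu b^2e_\mu).$$
The tensor $\mathsf M^*\phi$ is divergence free, so Lemma 5.5 applies to the first integral in (5.5). The second is a sum of null forms up to $O(\|c'\|_{\mathcal A}e_\mu^2)$, because $\partial\mathfrak m=\partial H+O(b)$.

Let $\nu'$ be the lowest frequency of one of these null forms, and let $C_1$ be a large constant. If $\nu'\le C_1\nu$, we use (5.2). If $\nu'>C_1\nu$, the form is admissible apart from tails, and we use Proposition 5.4. The sums over the other frequencies are geometric. Hence (5.5) is bounded by
$$R_\nu\big(\varepsilon\nu^{\delta-0.72}+\varepsilon\nu^{-0.29}(1+\mathfrak S)\big)e_\mu^2\lesssim\varepsilon\nu^{-0.146}(1+\mathfrak S)e_\mu^2.\qquad∎$$

*Proof of Theorem 5.2.* Since $0.146-\frac17>0.003$, summing Proposition 5.6 gives $\mathfrak S\lesssim\varepsilon(1+\mathfrak S)$. Thus $\mathfrak S\lesssim\varepsilon$ and $\nu^{1/7}\mathfrak q_\nu\lesssim\varepsilon\nu^{-0.003}$. Now apply Proposition 5.4. ∎

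## 6. Hyperbolic estimates (Theorem 3.3)

### 6.1. Decay at high frequencies

**Proposition 6.1.** *Under (4.1), the estimate (3.2) holds on $I$ with $\mathcal E_p$ in place of $\mathcal D_p$.*

*Proof.* Put $\Psi=e^{-t_0}\Omega h$ and $\psi=A_\mu\Psi$. Let $\mathcal P=\mathfrak m^{\alpha\beta}\nabla^2_{\alpha\beta}$, where the connection of $\bar{\mathbf g}$ is used on the derivative indices. By (4.3) and the conformal covariance of the wave operator,
$$\mathcal P\Psi_{ij}=e^{-t_0}\Omega\,(\partial_iZ_j+\partial_jZ_i+Q_{ij}+\mathcal R_{ij}),\tag{6.1}$$
with a new $\mathcal R$ obeying the same bound.

Use the inner product on tensors defined by the *true* metric $g$, and set
$$J^\alpha=\varpi^2\Big(\mathfrak m^{\alpha\beta}\langle\nabla_\beta\psi,\nabla_0\psi\rangle-\tfrac12\delta^\alpha_0\,\mathfrak m^{\beta\beta'}\langle\nabla_\beta\psi,\nabla_{\beta'}\psi\rangle\Big),\qquad \mathscr E(t)=-\int_{\Sigma_t}J^0\,d\mu_{\bar g}.$$
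By (2.2) and (2.5), $\mathscr E^{1/2}$ is comparable to $e^{t-t_0}\|A_\mu u\|_{H^0}$ with constants independent of $T$, up to an error $O((\varepsilon+\mu^{-0.4})e_\mu)$.

We have $\mathscr E'=-\int\operatorname{div}_{\bar{\mathbf g}}J$. It thus suffices to show that the spacetime integral of $\operatorname{div}J$ is nonnegative up to $O((\varepsilon+\mu^{-0.2})e_\mu^2)$. Call errors of this size *harmless*.

We estimate errors with a partition of unity subordinate to the balls $B_1$. In a chart, up to lower order terms, $A_\mu$ is a sum over $\lambda\gtrsim\mu$ of rapidly decaying averages of $\tau_zP_\lambda$ with smooth scalar coefficients. The lower order terms gain $\lambda^{-1}$, and they are harmless by (5.2). There are four groups of terms.

**(a) Terms present when $\mathbf g=\eta$.** Up to $O(\varepsilon|\partial\psi|^2+|\psi||\partial\psi|)$, these are the term containing $\partial\varpi$ and
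$$\varpi^2\Big(\bar k^{ab}\langle\nabla_a\psi,\nabla_b\psi\rangle-\tfrac12(\operatorname{tr}\bar k)\,Q_0(\psi,\psi)\Big).$$
The term with $\partial\varpi$ is nonnegative by (2.2) and the dominant energy condition. The term with $\bar k^{ab}$ is nonnegative by (2.1). The last term is harmless after an integration by parts. Indeed, in the weighted norms $\psi=O(e_\mu/\mu)$ and $\mathcal P\psi=O(b^2\mu^{0.4}e_\mu)$.

**(b) Derivatives of the perturbed coefficients.** We have $\partial(\mathfrak m-\bar{\mathbf g}^{-1})=\partial H+O(\varepsilon b)$ and $\partial_aH^{ab}=0$. The main terms therefore have the form
$$f\,\partial_tH^{ab}\partial_a\psi\,\partial_b\psi,\qquad f\,Q_0(h,\psi)\,\partial_t\psi,\qquad f\,\partial_th\,Q_0(\psi,\psi).$$
They give null forms with two frequencies $\gtrsim\mu$. By Theorem 5.2 their sum is $O(\varepsilon e_\mu^2)$.

**(c) The term $\varpi^2\langle[\mathcal P,A_\mu]\Psi,\nabla_0\psi\rangle$.** The principal symbol of $A_\mu$ is a function of $|\xi|_{\bar g}$. So for $\mathbf g=\eta$ the commutator is $-2(\partial_tA_\mu)\nabla_0$ to leading order. The resulting quadratic form in $\nabla_0\Psi$ has symbol
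$$2\varpi^2\big(1-\varphi(|\xi|_{\bar g}/\mu)\big)\,\partial_t\big[\varphi(|\xi|_{\bar g}/\mu)\big].$$
This is nonnegative by (2.1). By the sharp Gårding inequality, the form is nonnegative up to a harmless error.

The rest of the commutator is $[\mathfrak m-\bar{\mathbf g}^{-1},A_\mu]\partial^2\Psi$, up to $O(\varepsilon e_\mu)$ in $L^2$. By Lemma 5.5 and Theorem 5.2 it contributes $O\big(\varepsilon\sum_{\lambda,\lambda'\gtrsim\mu}e_\lambda e_{\lambda'}\big)$, which is harmless.

**(d) The term $\varpi^2\langle A_\mu\mathcal P\Psi,\nabla_0\psi\rangle$.** We use (6.1), in which $\mathcal R$ is harmless. The relation $\partial h=S\,\partial H+\mathcal G$ and Lemma 4.1 give
$$g^{ia}g^{jb}\nabla_0\psi_{ab}=f\,A_\mu\partial_tH^{ij}+O_{L^2}(b\mu^{-0.6}e_\mu),$$
with a *scalar* coefficient $f$. This is the reason for using $g$ in the inner product. The remainder is harmless, since $A_\mu(\partial Z+Q)=O_{L^2}(b\mu^{0.4}e_\mu)$.

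The pairing of the main term with $A_\mu Q$ is harmless by Lemma 5.5 and Theorem 5.2. In the pairing with $A_\mu\partial_iZ_j$, truncate $f$ at frequency $\mu$ and integrate $\partial_i$ by parts. Since $\partial_iH^{ij}=0$, both operations leave only $O(b^2\mu^{\delta-0.6}e_\mu^2)$. ∎

### 6.2. Proof of Theorem 3.3

**Step 1. Improving the bootstrap.** The solution satisfies the linear system of Lemma 2.2 with errors $O(\varepsilon\mathcal E_q+Me^{-t_0/2})$. Hence
$$\|u\|_{H^{-1}}+\|Y\|_{H^1}\lesssim\mathcal D_q+\varepsilon\mathcal E_q.$$
Interpolating with $\|u\|_{\mathcal B^p}$ and (4.2) gives, for every $\sigma>0$,
$$\|u\|_{H^0}+\|Y\|_{\mathcal B^{p+0.6}}\le\sigma\mathcal E_p+C_{T,\sigma}(\mathcal D_p+\varepsilon\mathcal E_p).$$
Use this in (2.4), and in (2.3) for $\mu\le\mu_0$. Use Proposition 6.1 for $\mu>\mu_0$. Choosing $\mu_0$ large, then $\sigma$ small, and then $\varepsilon$ small, we obtain $\mathcal E_p\lesssim\mathcal D_p$.

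Together with Proposition 4.6, this replaces $\varepsilon$ by $C_T\varepsilon^2$ in (4.1). By continuity, (4.1), (3.1) and (3.2) hold as long as the regular solution exists in the slab.

**Step 2. Continuation.** By the case $p=q'$, the quantity $U$ is bounded in $L^\infty\mathcal B^{1.26}\cap L^2L^\infty$. For integers $j\ge2$, let $X_j=1+\|u\|_{H^j}+\|V\|_{H^{j+1}}$. We bound $X_j$ by induction.

The square $u^2$ is bounded in $H^{j-1}$. For $j=2$ this follows from the product rule, and for $j>2$ from the induction hypothesis. So (2.6) gives $\|Y\|_{H^{j+1}}\lesssim X_j$. Differentiating (2.6) once more and using Moser's inequalities gives
$$\|Y\|_{H^{j+2}}\lesssim(1+\|U\|_{L^\infty})X_j.$$
The classical energy estimate for (2.4) and (2.5) then reads
$$X_j(t)\lesssim X_j(t_0)+\int_{t_0}^t(1+\|U\|_{L^\infty})X_j\,dt'.$$
Thus every $X_j$ stays bounded, and Lemma 2.1 continues the solution to $t_0+T$. ∎

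## 7. Low frequencies and the choice of gauge (Theorem 3.4)

In this section implicit constants are **independent of $T$**. Let $t_1=t_0+T$. First solve on $[t_0,t_1]$ with $F=0$, using Theorem 3.3. Let $\mathcal D_p$ refer to this solution, and write
$$\mathrm{Err}=C_T\big(\varepsilon\mathcal D_q+Me^{-t_0/2}\big).$$
We regard $\mathbf h$ as a tensor on Minkowski space. Let $\dot{\mathbf R}$ be its linearized Riemann tensor. By the vacuum equations and (3.1), the linearized Ricci tensor is $O(\mathrm{Err})$ in $H^{-1}$. Here we use that curvature contains no second time derivatives of $Y$. Similarly, $u$ differs from the linearized data of $\mathbf h$, and $V$ differs from $\mathcal V'u$, by $O(\mathrm{Err})$ in $H^0$.

### 7.1. Decay of the curvature

**Lemma 7.1.** *We have $\dot{\mathbf R}=W+W'$, where*
$$\|W(t)\|_{\mathcal B^{p-1}}\lesssim e^{-(t-t_0)/2}\mathcal D_p,\qquad \|W'(t)\|_{H^{-2}}\le\mathrm{Err}.$$

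*Proof.* The linearized Weyl tensor satisfies the Bianchi equations, with a source linear in the derivatives of the linearized Ricci tensor. Let $W$ solve the homogeneous *evolution* equations for the electric and magnetic parts, with the same data at $t_0$. By the estimates of Section 4 at $t=t_0$, these data are $O(\mathcal D_p)$ in $\mathcal B^{p-1}$.

The evolution system is symmetric hyperbolic. Absorbing the time derivative of the source into the unknown, we obtain the bound for $W'$.

By conformal covariance, $\Omega^{-1}W$ solves the evolution equations for the metric $\bar{\mathbf g}$. Let $\mathcal Q$ be its Bel–Robinson tensor. The identity $\bar D^\alpha\mathcal Q_{\alpha000}=0$ uses only the evolution equations; see [CK, Ch. 7]. It gives
$$\frac d{dt}\int\varpi^2\mathcal Q_{0000}\,d\mu_{\bar g}=-\int\Big(3\varpi^2\,\bar k^{ab}\mathcal Q_{ab00}+\mathcal Q_{\alpha000}\bar D^\alpha\varpi^2\Big)d\mu_{\bar g}\le0 .$$
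The second term has the stated sign by (2.2). The first has it because, by (2.1),
$$\bar k^{ab}\mathcal Q_{ab00}=(\partial_t\log a)\,\mathcal Q(\partial_t+\partial_\varrho,\partial_t-\partial_\varrho,\partial_t,\partial_t)\ge0 .$$

Thus the propagator for $\varpi\Omega^{-1}W$ is a contraction on the unweighted space $L^2(\bar g)$. Commute the system with $\bar\nabla$. Its principal part is parallel, so the only new term of top order is $\bar k\cdot\bar\nabla$, and $\bar k\le\bar g$. The propagator is therefore $O(e^{t-t_0})$ on $H^1(\bar g)$. The same argument for the adjoint gives this bound on $H^{-1}(\bar g)$.

Real interpolation and (2.2) now give $\|W(t)\|_{\mathcal B^{p-1}}\lesssim e^{(|p-1|-1)(t-t_0)}\mathcal D_p$. ∎

### 7.2. The perturbation is nearly pure gauge

**Proposition 7.2.** *There is a regular vector field $X^1$ along $\Sigma_{t_1}$ with $\|X^1\|_{H^{-1}}\le C_T\mathcal D_q$ and*
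$$\|u(t_1)+\mathcal KX^1\|_{H^{-3}}\lesssim T^{-1}\mathcal D_q+\mathrm{Err}.$$

*Proof.* **Step 1. Potentials.** In Cartesian coordinates define the $1$-forms
$$\omega_{\mu\nu}=\tfrac12(\partial_\mu\mathbf h_{\nu\sigma}-\partial_\nu\mathbf h_{\mu\sigma})\,dx^\sigma,\qquad \alpha_\nu=\tfrac12\mathbf h_{\nu\sigma}\,dx^\sigma-x^\mu\omega_{\mu\nu}.$$
They take values in $\mathfrak{so}(1,3)$ and $\mathbb R^{1+3}$. We measure the values of $\omega$ and $\Omega^{-1}\alpha$ in the frame of $\mathbf n$. Direct differentiation shows that $d\omega$ is $\dot{\mathbf R}$ up to sign, and that $d\alpha_\nu=-x^\mu d\omega_{\mu\nu}$. On $\Sigma_{t_0}$ both forms are $O(\mathcal D_q)$ in $H^0$.

Suppose we replace $(\alpha,\omega)$ by $(\alpha',\omega')=(\alpha+d\xi,\omega+d\Xi)$, and put $X_\nu=\xi_\nu+x^\mu\Xi_{\mu\nu}$. Then $\vartheta_\nu=\alpha'_\nu+x^\mu\omega'_{\mu\nu}$ satisfies
$$2\vartheta_{(\nu\sigma)}=(\mathbf h+\mathcal L_X\eta)_{\nu\sigma},\qquad d\vartheta_\nu=dx^\mu\wedge\omega'_{\mu\nu}.$$
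So $\vartheta$ is a linearized coframe for $\mathbf h+\mathcal L_X\eta$, and $\omega'$ is its connection form. The fundamental forms of a slice are determined by the pullbacks of the coframe and connection, with one tangential derivative. It therefore suffices to make the pullbacks of $\alpha'$ and $\omega'$ to $\Sigma_{t_1}$ small in $H^{-2}$.

**Step 2. Transport.** Let $\zeta=\varrho-t$ and $\mathbf Z=\partial_t-K\chi_*(\zeta)\partial_\varrho$, where $K$ is a large constant. Let $\Theta_t:\Sigma_{t_1}\to\Sigma_t$ be the flow of $\mathbf Z$. Choose $\xi$ and $\Xi$ vanishing at $t_0$ such that $\alpha'(\mathbf Z)=\omega'(\mathbf Z)=0$. They are $O(C_T\mathcal D_q)$ in $H^0$. By Cartan's formula, on $\Sigma_{t_1}$,
$$\omega'=\Theta_{t_0}^*\omega+\int_{t_0}^{t_1}\Theta_t^*(\iota_{\mathbf Z}d\omega)\,dt,$$
and likewise for $\alpha'$.

We estimate $\Theta_t^*$ in $H^{-2}$ separately on each unit interval of $\varrho$. Along the flow, $\dot\zeta=-1-K\chi_*(\zeta)$. Hence the radial distortion is bounded in terms of $K$, and the images of these intervals overlap boundedly. Each trajectory has at most three stages.

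* It spends a time $\sigma$ in $\{\zeta\ge3\}$. There $m$ is multiplied by $e^{-N(1+K)\sigma}$ and $\Omega^{-1}$ by $e^{K\sigma}$, up to constants. The radius $a$ and the boost change by factors $O(e^\sigma)$, which costs $e^{C\sigma}$ with $C$ independent of $K$. Since $N>1$, we can fix $K$ so that the total factor is $O(e^{-\sigma})$.
* It crosses $\{2\le\zeta\le3\}$ in time at most $1$.
* It stays at fixed $y$ in $\{\zeta\le2\}$. There $m\simeq1$ and $\Omega\simeq e^t$. With all derivatives, $\bar g$ is equivalent to the hyperbolic metric, and $\mathbf n$ is boundedly boosted from $\hat y=(\langle y\rangle,y)\in\mathbb H^3$. So the norm of a form of type $\omega$ stays bounded, and that of a form of type $\alpha$ decays like $e^{-t}$.

A trajectory from $\Sigma_t$ that ends in $\{\zeta\ge-T/2\}$ has $\sigma\ge t_1-t-T/2-4$.

Let $\chi$ be a smooth function of $\zeta/T$, equal to $1$ for $\zeta\le-T/2$ and to $0$ for $\zeta\ge-T/4$. By Lemma 7.1, in $H^{-2}(\Sigma_{t_1})$,
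$$\|\omega'\|\lesssim\mathcal D_q+\mathrm{Err},\qquad \|\alpha'\|+\|d\omega'\|+\|(1-\chi^2)\omega'\|\lesssim e^{-T/4}\mathcal D_q+\mathrm{Err}.\tag{7.1}$$

**Step 3. Rigidity of hyperbolic space.** Consider $\mathfrak{so}(1,3)$-valued $1$-forms on $\mathbb H^3$, with values measured in the frame of $\hat y$. By the Weitzenböck formula of Matsushima–Murakami [MM], the Hodge Laplacian $\Delta=dd^*+d^*d$ on these forms is bounded below by a positive constant; see also [HK, §1]. Hence $\Delta^{-1}:H^j\to H^{j+2}$ is bounded for every $j$.

Put $\Xi'=-d^*\Delta^{-1}(\chi\omega')$. Then
$$\omega'+d(\chi\Xi')=(1-\chi^2)\omega'+\chi\,\Delta^{-1}d^*\big(\chi\,d\omega'+d\chi\wedge\omega'\big)+\Xi'\,d\chi .$$
Since $d\chi=O(T^{-1})$, (7.1) bounds the right side by $T^{-1}\mathcal D_q+\mathrm{Err}$ in $H^{-2}$. Take $X^1$ to be the vector field associated with $\xi$ and $\Xi+\chi\Xi'$. ∎

### 7.3. Proof of Theorem 3.4

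**Step 1. Restoring regularity.** Let $\mathscr P$ be a properly supported parametrix for $\mathscr L_0$ on $\Sigma_{t_1}$. Set
$$X=X^1-\mathscr P(V+\mathscr L_0X^1),\qquad u^\flat=u+\mathcal KX,\qquad V^\flat=V+\mathscr L_0X .$$
Then $V^\flat$ is obtained by applying a smoothing operator to $V+\mathscr L_0X^1$. By Proposition 7.2,
$$\|u^\flat\|_{H^{-3}}+\|V^\flat\|_{H^3}\lesssim T^{-1}\mathcal D_q+\mathrm{Err}.\tag{7.2}$$
Since $\mathscr L_0X=V^\flat-V$, we also have $\|X\|_{\mathcal B^{p+2.6}}\le C_T\mathcal D_p$.

Consider the operator that sends $(h,\pi)$ to $\mathcal V'u$ and to the linearized Gauss and Codazzi tensors. Its principal symbol is injective. Indeed, the Gauss tensor and the spatial part of $\mathcal V'$ determine $|\xi|^2h$. The Codazzi tensor forces $\pi$ to be a multiple of $\xi\otimes\xi$, and the trace condition then forces $\pi=0$.

The Gauss and Codazzi tensors are components of $\dot{\mathbf R}$, and they vanish on $\mathcal KX$. A left parametrix, Lemma 7.1 and (7.2) therefore give
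$$u^\flat=u^a+u^b,\qquad \|u^a\|_{\mathcal B^p}\lesssim T^{-1}\mathcal D_p+\mathrm{Err},\qquad \|u^b\|_{H^{-1}}\le\mathrm{Err}.\tag{7.3}$$

**Step 2. The source.** Let $Y[X]$ be the linearized lapse and shift of $\mathcal L_X\eta$. It equals $\partial_tX$ plus a spatial operator of order one applied to $X$. Extend $X$ to the slab by solving
$$\partial_t(\mathscr L_0X)=\kappa Y[X].$$
Since $\mathscr L_0-\kappa$ is invertible, this is a linear ordinary differential equation in $\mathcal B^{p+2.6}$.

Let $\chi(t)$ vanish near $t_0$ and equal $1$ near $t_1$. Define
$$F=\partial_t\big(\mathscr L_0(\chi X)\big)-\kappa Y[\chi X]=\chi'(t)(\mathscr L_0-\kappa)X .$$
This source is regular and supported in the interior of the slab, and $\mathcal F_p\le C_T\mathcal D_p$. For small $\varepsilon$, Theorem 3.3 gives a second solution $(u^\sharp,V^\sharp,Y^\sharp)$ with the same data and with source $F$.

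The tensor $\mathcal L_{\chi X}\eta$ solves the linearized system exactly, with source $F$ and zero data. Lemma 2.2 applied to the difference gives
$$\|u^\sharp-u-\mathcal K(\chi X)\|_{H^{-1}}+\|Y^\sharp-Y-Y[\chi X]\|_{H^1}\le\mathrm{Err}.\tag{7.4}$$

**Step 3. Contraction.** At time $t_1$, (7.3) and (7.4) show that $u^\sharp-u^a$ is $O(\mathrm{Err})$ in $H^{-1}$. It is also $O(C_T\mathcal D_p)$ in $\mathcal B^p$. By (2.4),
$$V^\sharp(t_1)-V^\flat=\kappa\int_{t_0}^{t_1}\big(Y^\sharp-Y-Y[\chi X]\big)\,dt .$$
This is $O(\mathrm{Err})$ in $H^1$ and $O(C_T\mathcal D_p)$ in $\mathcal B^{p+1.4}$. By interpolation, for every $\sigma>0$,
$$\|u^\sharp-u^a\|_{H^0}+\|V^\sharp-V^\flat\|_{\mathcal B^{p+0.6}}\le\sigma\mathcal D_p+C_{T,\sigma}\mathrm{Err}.$$
In (2.3), use this bound and (7.3) for $\mu\le\mu_0$, and use (3.2) for $\mu>\mu_0$. Together with (7.2), we obtain
$$\mathcal N_p^\sharp(t_1)\le\Big(\frac CT+C_T\mu_0^{-0.1}+C\mu_0^2\sigma+C_{T,\mu_0,\sigma}\,\varepsilon^{1/2}\Big)\mathcal D_p+C_{T,\mu_0,\sigma}Me^{-t_0/2}.$$
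Choose $T$, $\mu_0$, $\sigma$ and $\varepsilon$, in this order, so that the bracket is at most $\frac12$. ∎

## 8. Conclusions

**Proposition 8.1.** *The spacetime constructed in Section 3.4 is future causally geodesically complete. It is the whole future of $\Sigma_0$ in the maximal development.*

*Proof.* The metric $\Omega^{-2}\mathbf g$ is uniformly close to $\bar{\mathbf g}$, and the slices are complete. Hence each $\Sigma_t$ is a Cauchy hypersurface, and $t\to\infty$ along every future inextendible causal curve.

Let $\Upsilon(\lambda)$ be a future inextendible causal geodesic, with $\mathbf g(\dot\Upsilon,\dot\Upsilon)\in\{0,-1\}$. Its energy $P=-\mathbf g(\dot\Upsilon,\partial_t)$ satisfies $P\simeq\Omega^2\dot t$ and
$$\dot P=-\tfrac12(\partial_t\mathbf g)(\dot\Upsilon,\dot\Upsilon).$$
Since $0\le\partial_t\log\Omega\le1$ and $\bar k\ge0$, this gives
$$\dot P\le1+CP\,\dot t\;\big\|\partial_t(\Omega^{-2}\mathbf g-\bar{\mathbf g})\big\|_{L^\infty(\Sigma_t)}.$$
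Suppose the affine length is finite. Then $P$ is bounded, by (3.3) and Grönwall's inequality. Since $\Omega\ge1$, it follows that $\dot t$ is bounded. This contradicts $t\to\infty$.

Finally, every point to the future of $\Sigma_0$ in the maximal development lies on a timelike geodesic issuing from $\Sigma_0$. By completeness, that geodesic stays in the region we have constructed. ∎
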